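\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\bar\theta}

\begin{document}

\title{Optimal bifactor approximation for uncapacitated facility location under every power of a metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the uncapacitated facility location problem (UFL) in which a connection costs the $p$-th power of a metric distance. For all real $p\ge1$ and $\gamma\ge1$ we give a randomized LP-rounding algorithm with bifactor guarantee
\[
\bigl(\gamma,\;1+(3^p-1)e^{-\gamma}\bigr),
\]
which matches the approximability lower bound at every point. Byrka and Aardal proved the case $p=1$, $\gamma\ge1.6774$, and the rest of the curve for $p=1$ was reached in 2026. To our knowledge, the full curve was not known for any $p>1$. For squared metrics we obtain the optimal Lagrangian multiplier preserving factor $1+8/e\approx3.943$.
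\end{abstract}
{\bf Key words.} Facility location, bifactor approximation, iterative rounding, $k$-means.

\section{Introduction}

\subsection{Background on facility location with powers of distances}

An instance of UFL consists of facilities $\mathcal F$ with opening costs $f_i\ge0$, clients $\mathcal C$, and connection costs $c_{ij}\ge0$. A solution opens some facilities and pays for them and for the cheapest connection of each client. We fix a real $p\ge1$ and assume that $c_{ij}=d_{ij}^{\,p}$, where
\begin{equation}\label{tri}
d_{hj}\le d_{hj'}+d_{ij'}+d_{ij}\qquad(h,i\in\mathcal F,\ j,j'\in\mathcal C).
\end{equation}
The case $p=1$ is metric UFL. The case $p=2$ contains the Lagrangian relaxation of metric $k$-means.

A \emph{$(\lambda_f,\lambda_c)$-approximation algorithm} has expected cost at most $\lambda_fF^*+\lambda_cC^*$ whenever some solution has opening cost $F^*$ and connection cost $C^*$. The reduction of Guha and Khuller~\cite{GK}, in the form given by Jain, Mahdian and Saberi~\cite{JMS}, excludes $\lambda_c<1+(3^p-1)e^{-\lambda_f}$.

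For $p=1$, Byrka and Aardal~\cite{BA} reached this curve for $\lambda_f\ge1.6774$ and deduced a $1.5$-approximation, which Li~\cite{Li} improved to $1.488$. The recent $k$-median rounding of OpenAI~\cite{OAI} reaches the whole curve up to an arbitrarily small loss, as follows from an observation in~\cite{B2}. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM} removed the loss. The constants for $p=1$ therefore cannot be improved any further.

Less is known for $p>1$. Fernandes, Meira, Miyazawa and Pedrosa~\cite{FMMP} carried the cluster-based analysis over to $p=2$. They reach the curve for $\lambda_f$ from about $2$ upwards, which gives the optimal single factor $2.04$. At the other end, a $(1,\lambda)$-approximation is in particular Lagrangian multiplier preserving (LMP) with factor $\lambda$. Byrka et al.~\cite{B1} obtained the LMP factor $(3^p+1)/2$, which is $5$ for $p=2$. Dual-fitting algorithms for $p=2$ are given in~\cite{CCG,ACC}. We know of no earlier algorithm that attains $1+8/e$ in general metrics. Euclidean instances admit smaller factors~\cite{B2,ACC}.

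\subsection{Some basic techniques}

We use the \emph{iterative rounding} of~\cite{B1}. It repeatedly opens a random facility and reduces the fractional openings around it, preserving all marginals. A client is analyzed through a potential made of its surviving fractional assignment and its best open facility.

Several further ideas are due to~\cite{OAI}. The reduction tapers off linearly with distance. The potential has a coefficient that depends on time and on the surviving mass. Cheap surviving assignments are still tracked after one of the client's own facilities opens. Finally, surplus is transferred between near and far facilities in a comparison inequality. Our calculation for one opening, in Lemma~\ref{potential}, follows the presentation of these ideas in~\cite{HMM}.

\subsection{Our contribution}

We determine the bifactor approximability of UFL for every exponent.

\begin{theorem}\label{main}
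Let $p,\gamma\ge1$. Given a feasible fractional solution $(x^*,y^*)$, algorithm $A_p(\gamma)$ opens each facility $i$ with probability at most $\gamma y^*_i$. The expected connection cost of each client $j$ is at most
\[
\bigl(1+(3^p-1)e^{-\gamma}\bigr)\sum_ic_{ij}x^*_{ij}.
\]
\end{theorem}

For $p=1$ this recovers the curve of~\cite{BA,OAI,HMM}. The new range is $p>1$. The algorithm performs polynomially many operations on real numbers, including powers, exponentials and uniform sampling. We do not discuss finite precision.

The difficulty for $p>1$ is that detours become $3^{p-1}$ times more expensive, while the saving from tracking cheap assignments stays the same. Strict convexity of $d\mapsto d^p$ must make up the difference, without any loss on the tight instances. Lemma~\ref{key} shows that it does. To create room for this lemma we add a concave term to the potential and use a second saving, given in Lemma~\ref{half}.

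\paragraph{Sketch of the algorithm.}
\begin{enumerate}
\item Solve the LP relaxation.
\item While a unit of fractional opening remains, open a random facility and reduce the openings near it.
\item Open at most one of the remaining facilities.
\item Spend the budget $(\gamma-1)y^*$ on independent openings.
\end{enumerate}

Section~\ref{prelim} contains the relaxation and the geometric facts we need. Section~\ref{taper} describes the reduction in Step~2 and proves the main lemma. Theorem~\ref{main} is proved in Section~\ref{alg} and shown to be optimal in Section~\ref{lower}. Section~\ref{variants} treats two variants of the problem.

\section{Preliminaries}\label{prelim}

\subsection{LP relaxation}

We round solutions of the standard relaxation
\[
\min\Bigl\{\sum_if_iy_i+\sum_{i,j}c_{ij}x_{ij}\ :\ \sum_ix_{ij}=1\ \ (j\in\mathcal C),\quad 0\le x_{ij}\le y_i\le1\Bigr\}.
\]
Neither optimality nor the dual is used in the rounding.

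\subsection{Costs between facilities}

Write $t_+=\max(t,0)$ and
\[
\tau=3^{p-1},\qquad \eta=1/\tau,\qquad \kappa=3-\eta,\qquad \eps=\tfrac58(1-\eta),
\]
so that $\tau\kappa=3^p-1$. Let $H(x,y)=(1-\eps)(x+y)+2\eps\sqrt{xy}$. For facilities $h\ne i$ put
$\Delta_{hi}=\min_j2\bigl((d_{hj}+d_{ij})/2\bigr)^p$, and put $\Delta_{ii}=0$.

\begin{lemma}\label{geo}
For all $h,i,j$ we have $c_{hj}\le\tau(c_{ij}+\Delta_{hi})$ and $\Delta_{hi}\le H(c_{ij},c_{hj})$.
\end{lemma}
\begin{proof}
The first claim follows from (\ref{tri}) and convexity of the $p$-th power. By homogeneity and continuity, the second reduces to
$\cosh^p(z/p)\le(1-\eps)\cosh z+\eps$ for $z\ge0$. Equality holds at $0$. Comparing derivatives, with $w=\tanh(z/p)$, we see that it suffices to have
\[
2w\le(1-\eps)\bigl[(1+w)^p-(1-w)^p\bigr].
\]
For $p\le2$ the bracket is concave on $[0,1]$, hence at least $2^pw$. Moreover $1-\eps=(3+5\eta)/8\ge\eta^{5/8}\ge2^{1-p}$, because $3^5<2^8$.

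For $p\ge2$ the bracket is convex, hence at least $2pw$, and we need $p(3+5\eta)\ge8$. This holds for $p\le9/4$ since $\eta\ge1/5$, for $9/4\le p\le3$ since $\eta\ge1/9$, and trivially for $p\ge3$.
\end{proof}

\section{Tapering the fractional solution}\label{taper}

\subsection{Motivation and intuition}

Suppose that all facilities serving a client are at distance $1$ from it, and that mass $m$ of them survives. Ideally the client pays $1$ with probability $1-e^{-m}$ and $3^p$ otherwise. This cost equals
\[
(1-m)3^p+m\bigl(1+(3^p-1)\alpha(m)\bigr),\qquad\text{where }\alpha(m)=1-\frac{1-e^{-m}}m .
\]
On tight instances $m$ decays like $r=e^{-t}$, where $t$ is time. We may therefore replace $\alpha$ by a larger function of $m$ that touches it at $m=r$. The gap between the two is a reserve for clients whose mass decays more slowly.

\subsection{Details}

Let
\[
B(r)=\alpha'(r)=\int_0^1we^{-rw}\,dw=\frac{1-(1+r)e^{-r}}{r^2}.
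\]
This function is convex and decreases from $B(0)=1/2$ to $\beta_0=B(1)=1-2/e$. Also $|B'|\le\frac23B$, since $w$ has mean at most $2/3$ under the weight $we^{-rw}$. For a \emph{clock value} $r\in(0,1]$ put
\[
B=B(r),\qquad\theta=\kappa B/2\in[0.132\kappa,\ \kappa/4],\qquad \vt=1-\theta .
\]

Let $z\in[0,1]^{\mathcal F}$ have total mass at least $1$. For each $i$ with $z_i>0$ we choose $\rho_i>0$ such that
\[
K_{hi}=\min\Bigl\{1,\frac{(1-\Delta_{hi}/\rho_i)_+}{\theta}\Bigr\}\quad\text{satisfies}\quad\sum_hz_hK_{hi}=1 .
\]
This is a piecewise linear equation in $1/\rho_i$. It has a solution if the facilities with $\Delta_{hi}=0$ have mass less than $1$. Otherwise we set $\rho_i=0$ and choose values $K_{hi}\in[0,1]$, supported on those facilities, with $K_{ii}=1$ and $\sum_hz_hK_{hi}=1$. In both cases $K_{ii}=1$ and
\begin{equation}\label{kernel}
K_{hi}>0\Rightarrow\Delta_{hi}\le\rho_i(1-\theta K_{hi}),\qquad
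K_{hi}<1\Rightarrow\Delta_{hi}\ge\rho_i(1-\theta K_{hi}).
\end{equation}
Opening $h$ will multiply $z_i$ by $1-K_{hi}$.

For $m\in[0,1]$ let $\delta=(m-r)_+$ and
\[
A=A(r,m)=\alpha(r)+B\,(m-r)-\frac{\delta^2}{20}.
\]
As a function of $m$, this is nonnegative, increasing and concave, with slope at most $B$. For $m>0$ define
\[
P=m\,\partial_mA=m\Bigl(B-\frac\delta{10}\Bigr),\qquad R=\Bigl(B-\frac15\Bigr)\frac{\delta^2}m .
\]
The identity $(1+r)\alpha(r)+rB=r$ and its derivative give
$m-(1+m)A-P=r\,\partial_rA-B\,(m-r)^2+(3+m)\delta^2/20$. Hence
\begin{equation}\label{reserve}
m-(1+m)A-P+mR\le r\,\partial_rA .
\end{equation}
So $R$ is the reserve that we may spend. We first collect some estimates that do not involve $p$.

\begin{lemma}\label{scalar}
Let $r\le m$. Write $B=\beta_0+b+\ell$, where $b=B(1-\delta)-\beta_0$. Then $b,\ell\ge0$, $b+\ell\le0.2358$, $\ell\le\frac23(1-m)B$, and
\begin{align}
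A&\le\min\{0.45,\ 1/e+0.35b\},\label{s1}\\
A-R/2&\le1/e-(1-m)B/2,\label{s2}\\
P-R/(2v)&\le0.2716+0.0284v-(1-m)B/2\qquad(0<v\le1),\label{s3}\\
A+P-R&\le2/3-0.014-\ell,\label{s4}\\
(1-\tfrac32B)R&\ge\tfrac54b^2,\qquad\text{and}\qquad(1-B)R\ge\tfrac52b^2\ \text{ if }B\ge0.344.\label{s5}
\end{align}
\end{lemma}
\begin{proof}
The first claims follow from $1-\delta=r+(1-m)$ and the properties of $B$. Expand $B(1-\delta)=\sum_n\beta_n\delta^n$, where $\beta_n=\frac1{n!}\int_0^1w^{n+1}e^{-w}dw$. Then $\beta_n\le\beta_{n-1}/n$, and to six decimals
\[
\beta_0=0.264241,\quad\beta_1=0.160603,\quad\beta_2=0.056964,\quad\beta_3=0.014639 .
\]
By \emph{shifting} we mean increasing $r$ and $m$ together until $m=1$. Except in (\ref{s3}), we replace $R$ by its lower bound $(B-\frac15)\delta^2$.

(\ref{s1}). Shifting increases $A$, at rate $B+\delta B'$. At $m=1$ we have $dA/db=\delta\,(1-0.1/|B'(1-\delta)|)$, which is nonnegative and increases with $\delta$. So $A$ is convex in $b$ and rises from $1/e$ to $0.45$. The chord has slope less than $0.35$.

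(\ref{s2}). Shifting changes $A-R/2+(1-m)B/2$ at rate
\[
\tfrac12B-|B'|\bigl(\delta-\tfrac12\delta^2+\tfrac12(1-m)\bigr)\ge\tfrac12B-\tfrac58|B'|\ge0 .
\]
At $m=1$ the expression is
$\frac1e+\frac{\delta^2}{20}+\sum_{n\ge1}\bigl(\frac n{n+1}\beta_n-\frac12\beta_{n-1}\bigr)\delta^{n+1}$,
in which every positive power of $\delta$ has a nonpositive total coefficient.

(\ref{s3}). Maximizing a quadratic in $\delta$ and using $m(B/2-m/10)^2\le5B^3/27$, we get
\[
P+\frac{(1-m)B}2-\frac R{2v}\le\frac{(1+r)B}2+v\chi,\qquad \chi=\frac{5B^3}{54(B-1/5)} .
\]
It suffices to bound the right side at $v=0$ and $v=1$. The integral formula shows that $(r+c)B(r)$ is concave while $r+c\le2$. For $c=1$ its values at $r=0.5,\,0.6,\,0.7$ are $0.54122,\,0.54178,\,0.54055$ to five decimals, so it stays below $0.5432$. This settles $v=0$.

The function $\chi$ is convex in $B$. Its values at $\beta_0$, $0.38$ and $0.5$ give $\chi\le0.0283+0.086(B-0.38)_+$, which settles $v=1$ for $B\le0.38$. For larger $B$ we have $r<0.5$ and need $(r+1.172)B\le0.608$. This follows from concavity and the values $0.6041,\,0.6047,\,0.6033$ at $r=0.3,\,0.4,\,0.5$.

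(\ref{s4}). We have $A+P-R+B=1-e^{-r}+(1+2\delta-\delta^2)B+0.15\delta^2-m\delta/10$. Shifting changes this at rate at least $e^{-r}-2|B'|-\delta/10$. The rate is positive, since $e^r|B'|\le e\beta_1<0.44$ and $\delta e^r\le1$. Shifting also decreases $B$ by $\ell$, so it remains to consider $m=1$. There the power series of $A+P-R$ has negative coefficients from $\delta^3$ on, and so
\[
A+P-R\le0.63213+0.06061\delta+0.02303\delta^2-0.1079\delta^3-0.043\delta^4 .
\]
This polynomial has a single positive critical point, near $0.45$, and its maximum is below $0.6526$.

(\ref{s5}). The series gives
$(1-\frac\delta3)b\le\delta\bigl[\beta_1+(\beta_2-\frac{\beta_1}3)\delta+(\beta_3-\frac{\beta_2}3)\delta^2\bigr]\le0.162\delta$.
Thus $b\le\delta t$, where $t=0.162+(B-\beta_0)/3$. It remains to check
\[
(1-\tfrac32B)(B-\tfrac15)\ge\tfrac54t^2\ \text{ on }[\beta_0,\tfrac12],\qquad
(1-B)(B-\tfrac15)\ge\tfrac52t^2\ \text{ on }[0.344,\tfrac12].
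\]
Both differences are concave in $B$ and positive at the endpoints.
\end{proof}

We now come to the main lemma. In its application, the numbers $x_i$ are the connection costs of one client, scaled to have mean $1$. Put $\bar a=1+0.45\kappa/\eta$ and
\[
Q_s(x)=\kappa P+(\kappa A+\eta-1)x-\theta sm(x+1),\qquad
G(x,y)=\begin{cases}(y-x)_+/2,&y<\bar a,\\ y\,(1-x)_+,&y\ge\bar a.\end{cases}
\]

\begin{lemma}\label{key}
Let $r,m\in(0,1]$, and let $i,k$ be independent samples from a finite distribution. Let $x_i,\rho_i\ge0$ and $s_i,v_{ki}\in[0,1]$. Assume that $\E x_i=1$ and that $\rho_i(1-\theta v_{ki})\le H(x_i,x_k)$ whenever $v_{ki}<1$. Then
\[
\E\bigl[(1-\theta s_i)(1-v_{ki})\rho_i+\theta s_i(x_i+1)+v_{ki}Q_{s_i}(x_i)-\eta(1-v_{ki})G(x_i,x_k)\bigr]\le2+\kappa R .
\]
\end{lemma}

\begin{proof}
The left side is affine in each $s_i$, so assume $s_i\in\{0,1\}$. For $m\le r$ it increases with $m$ while $R=0$, so assume $m\ge r$. Write $x=x_i$, $y=x_k$, $s=s_i$, $v=v_{ki}$ and
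\[
u=1-v,\qquad\omega=\frac u{1-\theta v},\qquad g=1-\omega,\qquad\hat x=(1-x)_+,\qquad\hat y=(1-y)_+ .
\]
Since $\omega$ increases with $\theta$ and $\theta\le3/4$, we have
\begin{equation}\label{omega}
\omega^2\le\tfrac43u,\qquad 1-\omega^2\ge\tfrac12v,\qquad g+u\ge\tfrac23 .
\end{equation}

\paragraph{Reduction to a pointwise inequality.}
The hypothesis gives $u\rho_i\le\omega H(x,y)$. We also have
\[
2\omega\sqrt{xy}\le\omega^2+xy-(x-1)_+(y-1)_+ .
\]
This is the AM--GM inequality unless $x,y>1$. In that case the difference of the two sides is at least $(1-\omega)(2\sqrt{xy}-1-\omega)\ge0$. With $L=(1-\eps)g(x+y)+\eps(1-\omega^2)$ we obtain
\[
u\rho_i\le\bigl[(1-\eps)(x+y)+\eps(1+xy)\bigr]-L-\eps(x-1)_+(y-1)_+ .
\]
The bracket has mean $x+1$ over $k$. Moreover $1-\theta s\ge\vt$, and $\E(x-1)_+(y-1)_+=\E\hat x\hat y$. It therefore suffices to prove that
\begin{align*}
F(x,y)={}&(1-\theta s)L+\eta uG(x,y)-vQ_s(x)+R(\kappa-1+x)+\vt\eps\hat x\hat y\\
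&+\tfrac\eta3(\hat y-\hat x)+\zeta_s\hat x(1-y)
\end{align*}
is nonnegative for all $x,y\ge0$, $v\in[0,1]$ and $s\in\{0,1\}$. The two terms in the second line have mean zero, and we choose
\[
\zeta_0=\eta/2+0.21\eta^2/\kappa,\qquad\zeta_1=0.34\eta .
\]

\paragraph{Reduction to corners.}
Let $S=(1-\theta s)(1-\eps)g+\eta u/2-\zeta_s$. We shall prove:
\begin{itemize}
\item[(a)] $F_\infty:=(1-\theta s)(1-\eps)g-v(\kappa A+\eta-1-\theta sm)+R\ge0$;
\item[(b)] $F(1,1)\ge0.164v$;
\item[(c)] $F(1,0)\ge0$;
\item[(d)] $F(0,1)\ge0$;
\item[(e)] $F(0,1)+(\bar a-1)S\ge0$ and $S+\eta u/2\ge0$;
\item[(f)] $F(0,0)\ge0.34\eta u$ and $F(0,0)-\zeta_s-\vt\eps\ge-0.6v$.
\end{itemize}
These statements suffice, as we now show.

For $x\ge1$ drop the term with $G$. What remains has slope $F_\infty$ in $x$, is affine for $y\in[0,1]$, and is nondecreasing for $y\ge1$. So (a)--(c) apply.

The function $F(0,y)$ is affine on $[0,1]$, has slope $S$ on $[1,\bar a)$, jumps upwards at $\bar a$, and then has slope $S+\eta u/2$. So it is nonnegative by (d)--(f). For $x\le1\le y$ we use $G(x,y)\ge(1-x)G(0,y)$ and interpolate between $x=0$ and $x=1$.

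In the unit square, $F$ is piecewise affine in $x$ with one break, at $x=y$. On the diagonal,
\[
F(x,x)=(1-x)^2F(0,0)+x(1-x)N+x^2F(1,1),
\]
where
\[
N=F(0,1)+F(1,0)-\eta u/2=F(0,0)+F(1,1)-\zeta_s-\vt\eps .
\]
If $N<0$, then $N^2\le(\eta u/2)(0.436v)\le4F(0,0)F(1,1)$. Hence $F(x,x)\ge0$.

By continuity we may assume $v>0$. Put $\Omega=\omega/(1-\omega)$. Then
\[
g/v=1-\theta\omega,\qquad u/v=\vt\,\Omega,\qquad1/v=1+\vt\,\Omega .
\]
If $x+y=1$, then $L/v=(1-\theta\omega)(1+\eps\omega)=1-D$, where $D=(\theta-\eps)\omega+\eps\theta\omega^2$. We repeatedly use $\vt R\ge\frac54b^2$, which follows from (\ref{s5}), and
\begin{equation}\label{tool}
M_1\omega-M_2\Omega\le\bigl(\sqrt{M_1}-\sqrt{M_2}\bigr)_+^2\qquad(M_1,M_2\ge0).
\end{equation}
We treat $\eta$ as a variable in $[0,1]$, keeping $r,m,\omega$ fixed.

\paragraph{Case 1: $s=0$.}\mbox{}

(a) Use $\kappa A=2A+(1-\eta)A$, then (\ref{s1}), (\ref{s2}) and $(1-\eps)\theta\le(7+\eta)B/8$. This gives
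\[
F_\infty/v\ge\beta_0+(1-\eta)(0.007-0.35b)-\tfrac{7+\eta}8(\beta_0+b)\omega+\tfrac54b^2\Omega .
\]
The bound is affine in $\eta$, and we apply (\ref{tool}) at both ends. For $\eta=1$ use $\sqrt{\beta_0+b}\le\sqrt{\beta_0}+b$. For $\eta=0$ use $\sqrt{7(\beta_0+b)/8}\le0.4809+0.91b$ and
$(0.4809-0.208b)^2\le0.2313-0.189b\le0.2712-0.35b$.

(b) Here $L/v=(1-\theta\omega)(2-\eps g)\ge2-2\theta\omega-\eps g$. By (\ref{s4}) and $b\omega-\frac54b^2\Omega\le\omega g/5$,
\[
F(1,1)/v\ge\kappa\,(0.347-\beta_0\omega-\omega g/5)-\eps g .
\]
This is affine in $\eta$. As a quadratic in $\omega\in[0,1]$, it is at least $0.165$ for $\eta=1$ and at least $0.17$ for $\eta=0$.

(c), (d), (e) The second part of (e) follows from $1-\eps\ge\eta$, (\ref{omega}) and $\zeta_0\le0.605\eta$. For the first part, write
\[
\frac Sv=\frac{(1-\eta)(3-5\eta)}{32}+\frac{(1-\eps)\kappa}2\Bigl(\frac12-B\omega\Bigr)-\frac{0.21\eta^2}{\kappa v}.
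\]
The first term is at least $-\eta^2/80$, and $\kappa^2/4\ge2-\eta$. Hence
\[
(\bar a-1)S/v\ge0.9(2-\eta)(\tfrac12-B\omega)-0.1115\eta-0.0945\eta\vt\,\Omega .
\]
By (\ref{s4}), and by (\ref{s3}) taken at $v=1$, the three quantities to be bounded are at least $v$ times
\begin{align*}
\Phi_c&=\kappa(0.014+\ell)-D+\vt\,\bigl(\tfrac\eta3+\kappa R\bigr)\Omega,\\
\Phi_d&=\kappa(\tfrac1{30}+\tfrac34\ell)-D+\vt\,\bigl(\tfrac\eta6+(\kappa-1)R\bigr)\Omega,\\
\Phi_e&=\kappa(\tfrac1{30}+\tfrac34\ell)-D+\vt\,\bigl(0.072\eta+(\kappa-1)R\bigr)\Omega+0.9(2-\eta)(\tfrac12-B\omega)-0.1115\eta .
\end{align*}
Replace the product $\vt\eta$ by its lower bound $\eta(1-\frac32B)+B(\eta-\frac12)_+$. Each $\Phi$ is then concave in $\eta$ on $[0,\frac12]$ and on $[\frac12,1]$. So we check $\eta=0,\frac12,1$.

For $\eta=0$ we have $\Phi_e\ge\Phi_d$ and
\[
D\le0.0191\omega-0.2477\omega g+\tfrac32(b+\ell)\omega(1+\tfrac58\omega).
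\]
Minimize over $b$ using $\vt R\ge\frac54b^2$. This costs $t(1+\frac58\omega)^2\omega g$, with $t=0.15$ for $\Phi_c$ and $t=0.225$ for $\Phi_d$. The function $t(1+\frac58\omega)^2-0.2477$ is convex and negative at $0$, so it is at most $\omega$ times its value at $1$. Thus
\begin{align*}
\Phi_c&\ge0.042-0.0191-0.149\omega^2g,\\
\Phi_d&\ge0.1-0.0191-0.347\omega^2g-\tfrac3{16}(13\omega-12)\ell .
\end{align*}
Since $\omega^2g\le4/27$, the first bound is positive, and so is the second if $\omega\le12/13$. For larger $\omega$ use $g\le1/13$ and $\ell\le0.2358$.

For $\eta\in\{\frac12,1\}$ put $R'=(1-B)R$. Then $\vt R=R'$ for $\eta=1$, and we use $\vt R\ge\frac34R'$ for $\eta=\frac12$. Each bound is now affine in $(B,R',\ell)$, nonincreasing in $B$ and nondecreasing in $R'$ and $\ell$. By (\ref{s5}) we have $R'\ge0.8(b-0.08)$, so
$B\le\min\{\frac12,\ 0.3443+\ell+\frac54R'\}$. It is therefore enough to check the three vertices in the table below.

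For $\eta=\frac12$ we remove $\omega^2$ from $D$. We use $\omega^2\le\Omega/4$ in the starred entries and $\omega^2\le\omega$ in the others. Each bound then has the form $M_0-M_1\omega+M_2\Omega$. The table compares the right side of (\ref{tool}), rounded up, with $M_0$, rounded down.
\[
\begin{array}{cc|ccc}
\multicolumn{2}{c|}{(B,R',\ell)}&(0.3443,\,0,\,0)&(0.5,\,0.1245,\,0)&(0.5,\,0,\,0.1557)\\\hline
&\Phi_c&0.015<0.028&0.004<0.028&0.090<0.339\\
\eta=1&\Phi_d&0.0657<0.0666&0.0632<0.0666&0.176<0.300\\
&\Phi_e&0.350<0.405&0.330<0.405&0.617<0.638\\\hline
&\Phi_c&0.017<0.035^*&0.007<0.035^*&0.259<0.424\\
\eta=\frac12&\Phi_d&0.069<0.083^*&0.051<0.083^*&0.323<0.375\\
&\Phi_e&0.512<0.702&0.493<0.702&0.986<0.994
\end{array}
\]

(f) By (\ref{s3}) and (\ref{omega}), $F(0,0)-\zeta_0-\vt\eps\ge v(\eps/2-0.3\kappa)\ge-0.6v$. For the first claim, write
\[
F(0,0)=v\Sigma+u\bigl[\zeta_0+\vt\eps+(\kappa-1)R\bigr]-\eps(\omega^2-u),
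\]
where $\Sigma=\eps(2-\theta)+\zeta_0-\kappa P+(\kappa-1)R$. By (\ref{s3}),
\[
\Sigma\ge\tfrac7{16}\kappa\ell+\zeta_0-0.6\eta+(1-\eta)\bigl[0.35+\tfrac12R-\tfrac5{16}\kappa(\beta_0+b)\bigr].
\]
The last bracket is at least $\eta/8$, which we need only check for $\eta=0,1$. This is immediate if $\beta_0+b\le0.36$. Otherwise substitute $R\ge\frac52b^2/(1-\beta_0-b)$; the two resulting quadratics in $b$ have negative discriminants. Also
\[
\zeta_0-0.6\eta+\tfrac18\eta(1-\eta)=\eta\,(0.075-0.19\eta+0.125\eta^2)/\kappa\ge0 .
\]
Hence $\Sigma\ge\frac78\ell$. As $\zeta_0\ge\eta/2$, it remains to show that $\eps(\omega^2-u)\le v\Sigma+u(\vt\eps+R)$.

If $\theta\le0.72$, then $\omega^2\le u/(4\cdot0.72\cdot0.28)$, so $\omega^2-u\le\vt u$. If $R\ge0.053$, then $\vt\eps+R\ge\eps/3$ and (\ref{omega}) applies. In the remaining case $B>0.48$, and (\ref{s5}) gives $b\le0.106$. So $\ell\ge0.1$ and $\Sigma\ge\eps/8$. The first two bounds of (\ref{omega}) combine to $\omega^2-u\le u/4+v/8$, which completes this case.

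\paragraph{Case 2: $s=1$.}\mbox{}

(a) By (\ref{s1}), (\ref{s2}) and $\theta\ge B$,
\[
F_\infty/v\ge(1-\eps)\vt^2+B+0.55(1-\eta)-2/e .
\]
Since $\vt=1-B-(1-\eta)B/2$, we have
\[
(1-\eps)\vt^2\ge(1-B)^2-\tfrac18(1-\eta)(1-B)(5+3B)\ge(1-B)^2-0.55(1-\eta).
\]
So $F_\infty/v\ge\frac34-\frac2e>0$.

(b), (c) Adding (\ref{s2}) and (\ref{s3}) gives $\kappa R-Q_1(1)\ge2\theta-1.336+0.332(1-\eta)$. At $(1,1)$ the function $L/v$ is concave in $\omega$, so it is at least $\min\{2-\eps,2\vt\}=2\vt$. At $(1,0)$ it is at least $\vt$. Therefore
\[
F(1,1)/v\ge2\vt^2+2\theta-1.336\ge0.164,\qquad F(1,0)/v\ge\vt^2+2\theta-1.004>0 .
\]

(d) By (\ref{s3}),
\[
\frac{F(0,1)}v\ge\eta\Bigl(\frac1{15}+0.0568u+\frac u{6v}\Bigr)+(1-\eta)(0.1+0.0852u)-\vt D .
\]
Suppose $u\le2/3$. With $t=1-\theta\omega\in[0,1]$ we have
$\vt D=ut(\theta-\eps t)\le u\,\bigl(\eta/2+0.225(1-\eta)\bigr)$.
The resulting coefficient of $1-\eta$ is nonnegative. So is that of $\eta$, because (\ref{tool}), with $u$ in place of $\omega$, gives $0.4432u-u/(6v)<0.0664$.

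Suppose $u\ge2/3$. As $D$ is convex in $\omega$,
\[
\vt D\le\vt\,\bigl(1-\vt(1+\eps)\bigr)_+\le\frac1{4(1+\eps)}\le\frac\eta4+\frac2{13}(1-\eta),
\]
and again both coefficients are nonnegative.

(e) We show that $S\ge0$. The product $\vt g$ decreases with $\theta$ and is at least $4\theta\vt^2v^2$. Taking $\theta=\kappa/4$ gives
\[
\vt(1-\eps)g\ge\frac{(3-\eta)(3+5\eta)(1+\eta)^2}{128}v^2\ge\frac{9+25\eta+23\eta^2}{128}v^2\ge\frac{25}{64}\eta v^2 .
\]
Hence $S\ge\eta(\frac58v-0.4)^2$.

(f) By (\ref{s3}), $F(0,0)\ge\vt\eps(2-\omega^2)+0.34\eta-v(0.3\kappa-\theta)$. The second claim follows, since $0.3\kappa-\theta\le0.168\kappa<0.6$. By (\ref{omega}) we have $2-\omega^2\ge2v$, so the first claim follows from $0.3\kappa-\theta-2\vt\eps\le0.34\eta$. This inequality is affine in $\theta$, and it holds at $\theta=0.132\kappa$ and at $\theta=1$.
\end{proof}

\section{Our new algorithm}\label{alg}

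\noindent\textbf{Algorithm $A_p(\gamma)$}:
\begin{enumerate}
\item Take a fractional solution $(x^*,y^*)$. Set $z=y^*$ and $r=1$.
\item While $Z=\sum_iz_i\ge1$:
\begin{itemize}
\item replace $r$ by $rU^{1/Z}$, where $U$ is uniform on $(0,1)$;
\item compute the coefficients $K_{hi}$ for the current $z$ and $r$;
\item open one facility, choosing $h$ with probability $z_h/Z$;
\item replace every positive $z_i$ by $z_i(1-K_{hi})$.
\end{itemize}
\item Open at most one more facility, choosing $i$ with probability $z_i$.
\item Open each facility $i$ independently with probability $1-e^{-(\gamma-1)y^*_i}$.
\item Assign every client to its cheapest open facility.
\end{enumerate}

Since $K_{hh}=1$, each iteration shrinks the support of $z$. The next two lemmas concern Steps 2 and 3, started in an arbitrary state $(z,r)$. Both are proved by induction on the size of the support. A \emph{partial assignment} is a vector $w$ with $0\le w\le z$ and mass $m=\sum_iw_i\le1$. After $h$ is opened, the vector with entries $w_i(1-K_{hi})$ is a partial assignment for the new state.

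\begin{lemma}\label{half}
Facility $i$ is opened with probability $z_i$. For a partial assignment $w$ of mass $m$, some facility in its support is opened with probability at least $m/2$.
\end{lemma}
\begin{proof}
Both claims are clear if $Z<1$. Otherwise $i$ is opened with probability
$z_i/Z+\sum_h(z_h/Z)z_i(1-K_{hi})=z_i$.
Let $\mu_h=\sum_iw_iK_{hi}$, so that $\sum_hz_h\mu_h=m$. The second probability, multiplied by $Z$, is at least
\[
m+\sum_h(z_h-w_h)\frac{m-\mu_h}2\ge m+\frac{(Z-m)m}2-\frac m2\ge\frac{Zm}2 .\qedhere
\]
\end{proof}

Fix a client $j$ and write $c_i=c_{ij}$. For $\pi\ge0$, let $W(z,r,\pi)$ be the expected minimum of $\pi$ and the costs $c_i$ of the facilities opened from state $(z,r)$. Put $a(r,m)=1+\tau\kappa A(r,m)$. By (\ref{s1}) and monotonicity in $m$, we have $1\le a\le\bar a$.

\begin{lemma}\label{potential}
For every partial assignment $w$ with mass $m$ and cost $V=\sum_iw_ic_i$,
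\[
W(z,r,\pi)\le\phi(r):=(1-m)\pi+a(r,m)V .
\]
\end{lemma}
\begin{proof}
The claim is clear if $m=0$. If $Z<1$, Step 3 gives $W\le(1-m)\pi+V$. So let $m>0$ and $Z\ge1$. Let $W_h(r)$ be the value of $W$ after $h$ is opened at clock value $r$, with $\pi$ replaced by $\pi_h=\min\{\pi,c_h\}$. We show that for every $r$,
\begin{equation}\label{drift}
\sum_hz_h\bigl(W_h(r)-\phi(r)\bigr)\le r\phi'(r).
\end{equation}
This proves the lemma, because then
\[
W(z,r,\pi)=r^{-Z}\int_0^rt^{Z-1}\sum_hz_hW_h(t)\,dt\le r^{-Z}\int_0^r\bigl(t^Z\phi(t)\bigr)'dt=\phi(r).
\]

Assume first that $V>0$. Sample $i$ and $k$ independently from $w/m$. Put $x_i=mc_i/V$, $v_{ki}=K_{ki}$ and $\bar v_i=\E_kv_{ki}$. Write $a=a(r,m)$ and $a'=\partial_ma$. We split each weight $z_h$ into $w_h$ and $z_h-w_h$.

\paragraph{The weights $w_h$.}
We claim that
\[
W_h\le c_h-\frac Vm\sum_iw_i(1-K_{hi})G(x_i,x_h).
\]
If $x_h<\bar a$, apply Lemma~\ref{half} to the surviving assignment restricted to $\{i:c_i\le t\}$, and integrate over $t\in[0,c_h]$. If $x_h\ge\bar a$, apply the induction hypothesis, with $c_h$ in place of $\pi$, to the surviving assignment restricted to $\{i:x_i\le1\}$. Its coefficient is at most $\bar a$, and $x_h-\bar ax_i\ge x_h(1-x_i)$. The claim follows. Summing it gives
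\begin{equation}\label{in}
\sum_hw_h(W_h-\phi)\le V-m(1-m)\pi-maV-mV\,\E(1-v_{ki})G(x_i,x_k).
\end{equation}

\paragraph{The weights $z_h-w_h$.}
Opening $h$ decreases $m$ by $\mu=\sum_iw_iK_{hi}$ and $V$ by $\nu=\sum_iw_ic_iK_{hi}$. The function $a$ is concave in $m$ with slope at most $2\tau\theta$. So the induction hypothesis gives
\[
W_h-\phi\le\mu\pi_h-a\nu-a'\mu V+2\tau\theta\mu\nu .
\]
By the AM--GM inequality, $2\mu\nu\le\sum_iw_iK_{hi}^2(mc_i+V)$.

For fixed $i$, the weights $(z_h-w_h)K_{hi}$ sum to $1-m\bar v_i=(1-m)+m(1-\bar v_i)$. Let $s_i$ be the mean of $K_{hi}$ under these weights, or $0$ if they all vanish. By Lemma~\ref{geo} and (\ref{kernel}), the mean of $\pi_h$ is at most $\tau(c_i+(1-\theta s_i)\rho_i)$. It is also at most $\pi$. Therefore
\begin{align}
\sum_h(z_h-w_h)(W_h-\phi)\le\sum_iw_i\Bigl\{&(1-m)\pi+m(1-\bar v_i)\tau\bigl(c_i+(1-\theta s_i)\rho_i\bigr)\notag\\
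&+(1-m\bar v_i)\bigl(\tau\theta s_i(mc_i+V)-ac_i-a'V\bigr)\Bigr\}.\label{out}
\end{align}

\paragraph{The sum.}
When we add (\ref{in}) and (\ref{out}), the terms with $\pi$ cancel. Using $a=\tau(\eta+\kappa A)$ and $ma'=\tau\kappa P$, we get
\[
\sum_hz_h(W_h-\phi)\le V\bigl(1-(1+m)a-ma'\bigr)+\tau mV(1+\Lambda),
\]
where $\Lambda$ is the left side of Lemma~\ref{key} for the scaled radii $m\rho_i/V$. The hypothesis of that lemma holds by (\ref{kernel}) and Lemma~\ref{geo}. So $\Lambda\le2+\kappa R$, and the sum is at most
\[
\tau\kappa V\bigl(m-(1+m)A-P+mR\bigr).
\]
Now (\ref{reserve}) gives (\ref{drift}).

If $V=0$, then (\ref{kernel}) and Lemma~\ref{geo} give $(1-\bar v_i)\rho_i=0$ on the support of $w$. The two parts are at most $-m(1-m)\pi$ and $m(1-m)\pi$, so (\ref{drift}) holds again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{half}, facility $i$ is opened with probability at most $y^*_i+(\gamma-1)y^*_i$.

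Fix a client $j$ and let $C_j=\sum_ic_{ij}x^*_{ij}$. Apply Lemma~\ref{potential} with $w_i=x^*_{ij}$, $r=m=1$ and $\pi=\max_ic_{ij}$. Step 2 opens at least one facility, and $A(1,1)=1/e$. So the expected cost of $j$ after Step 3 is at most $(1+(3^p-1)/e)C_j$.

Step 4 can be simulated by running independent Poisson processes of rates $y^*_i$ for time $\gamma-1$, and opening every facility that has an arrival. Thin these processes to rates $x^*_{ij}$. With probability $1-e^{1-\gamma}$ some arrival remains. In that case the first one is at $i$ with probability $x^*_{ij}$, so it has expected cost $C_j$. Step 4 is independent of the earlier steps. Hence the expected cost of $j$ is at most
\[
(1-e^{1-\gamma})C_j+e^{1-\gamma}\Bigl(1+\frac{3^p-1}e\Bigr)C_j=\bigl(1+(3^p-1)e^{-\gamma}\bigr)C_j .\qedhere
\]
\end{proof}

To compare with every feasible solution at once, solve the relaxation with opening costs weighted by $\gamma$ and connection costs weighted by $1+(3^p-1)e^{-\gamma}$.

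\section{Optimality of the guarantee}\label{lower}

For completeness we repeat the argument of~\cite{GK,JMS,FMMP} for general $p$.

\begin{theorem}
If $\lambda_c<1+(3^p-1)e^{-\lambda_f}$, there is no polynomial-time $(\lambda_f,\lambda_c)$-approximation algorithm unless $NP\subseteq BPP$.
\end{theorem}
\begin{proof}
Write $\lambda_c=1+(3^p-1)(e^{-\lambda_f}-2\xi)$ with $\xi>0$. Take a Set Cover instance with $n$ elements and guess its optimum $k$. Sets become facilities of cost $(3^p-1)e^{-\lambda_f}n/k$, and elements become clients. The distance is $1$ for incidence and $3$ otherwise.

Run the algorithm polynomially many times. Suppose that the best run opens $\beta k$ sets and leaves a fraction $u$ of the elements uncovered. With high probability,
\[
u\le e^{-\lambda_f}(1+\lambda_f-\beta)-\xi\le e^{-\beta}-\xi\le e^{-\beta-\xi}.
\]
In particular $\beta\le1+\lambda_f$. Repeating this on the uncovered elements gives a cover of size at most $k(c\ln n+1+\lambda_f)$, where $c=(1+\lambda_f)/(1+\lambda_f+\xi)<1$. But approximating Set Cover within $c'\ln n$ is NP-hard for every $c'<1$~\cite{DS}.
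\end{proof}

In particular, for every $p\ge1$ the best single approximation factor is the root of $\gamma=1+(3^p-1)e^{-\gamma}$, and $A_p(\gamma)$ attains it. For $p=3/2$ this root is about $1.738$.

\section{Penalties and $k$-clustering}\label{variants}

Suppose that client $j$ may be left unserved at a penalty $\pi_j$. In the natural relaxation it has a partial assignment of some mass $m$ and cost $V$, and it pays $(1-m)\pi_j+V$. Lemma~\ref{potential} applies with $\pi=\pi_j$, and $a(1,m)\le a(1,1)$. In the analysis of Step 4, add a dummy process of rate $1-m$ and cost $\pi_j$. Theorem~\ref{main} then holds with penalties counted as connection costs.

Suppose instead that we round the $k$-clustering relaxation, which has the constraint $\sum_iy_i\le k$. Algorithm $A_p(1)$ opens at most $k$ facilities in expectation. Its expected cost is at most $1+(3^p-1)/e$ times the LP value, which is $1+8/e$ for metric $k$-means.

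\section{Concluding remarks}

The bound on the number of facilities in Section~\ref{variants} holds only in expectation, so we have not proved a $(1+8/e)$-approximation for $k$-means itself. Related roundings are converted in~\cite{B1,B2,OAI} into algorithms that respect the budget, at an arbitrarily small loss. It is natural to ask whether Lemma~\ref{key} can be carried through these conversions.

Our coefficients $K_{hi}$ depend on $p$. We do not know whether a single rounding can satisfy Theorem~\ref{main} for all exponents at once.

\end{document}
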